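# Universality of the GUE corners and of the discrete Hermite kernel at turning points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random interlacing arrays of integers with an arbitrary bounded finite-range interaction between the entries. Such arrays describe a stepped surface near a point where its disordered region meets a flat piece of the boundary. We prove that, on the scale $\sqrt N$, the only nontrivial limit of the first rows is the GUE corners process, up to a shift and a scale factor. For monotone models the shift and the scale are nonrandom. The sections of the limit are the determinantal processes with the discrete Hermite kernel of Borodin and Olshanski. No exact solvability is used: the proof rests on an inequality which compares the interacting array with a unitarily invariant random matrix.

As an application, we obtain the GUE corners limit for the six-vertex model with weights $\mathsf c\ge\max(\mathsf a,\mathsf b)$ in an arbitrary domain with three consecutive domain wall sides.

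## Introduction

In [BO1], answering a question of Biane, Borodin and Olshanski described the boundary of a random Young diagram near a special endpoint of its limit curve. The answer was a determinantal point process on $\mathbb Z_+=\{0,1,\dots\}$ with the *discrete Hermite kernel*
$$
K_s(k,k')=\frac1{\sqrt{2\pi\,k!\,k'!}}\int_s^\infty He_k(t)He_{k'}(t)e^{-t^2/2}dt,\qquad s\in\mathbb R,
$$
where $He_k$ are the monic orthogonal polynomials for the weight $e^{-t^2/2}$. This kernel has since appeared in other solvable models [BO2], [BNNS], and it is expected to be universal.

The process is a section of a two-dimensional object. Take an infinite GUE matrix with standard normal diagonal entries, and let $\xi^k_1\ge\dots\ge\xi^k_k$ be the eigenvalues of its upper left $k\times k$ corner. The array $\xi$ is the *GUE corners process*. The kernel $K_s$ governs the set of those $k$ at which the number of eigenvalues exceeding $s$ goes up (see §3). Okounkov and Reshetikhin [OR] predicted that $\xi$ appears at every *turning point* of a random stepped surface, that is, wherever the frozen boundary is tangent to a side of the domain.

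The prediction was checked for particular tiling models in [OR], [JN], [GP], [No], among others. Aggarwal and Gorin [AG] proved it for uniform lozenge tilings of general domains with three adjacent straight sides. For the six-vertex model it is known for the square with domain wall boundary conditions [Go1], [GL] and for certain integrable boundary weights [Di], [DR]; see the survey [GN]. All these proofs rely on exact formulas. To our knowledge, neither a nonsolvable interaction nor the six-vertex model in a general domain has been treated.

Near a flat side, a stepped surface is encoded by an interlacing array of integers $x^k_i$, where $1\le i\le k$ and $k$ is the distance to the side. By a *contact model* we mean a Gibbs measure on such arrays whose energy is a sum of periodic one-particle terms and of bounded terms involving several nearby particles (Definition 2.1). The interaction may have any sign and any strength, and it need not be translation invariant. We prove the following (see Theorems 5.1 and 6.1 and Corollary 5.6).

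**Theorem A.** *For each $N$ take a contact model whose $N$th row lies in an interval of length $O(N)$. Assume that the range, the strength and the period of the interaction are bounded uniformly in $N$.*

*(i) There are random variables $\mu_N$ and $\gamma_N\ge0$ such that, given their values, the array $(x^k_i-\mu_N)/\sqrt N$ is asymptotically distributed as $\sqrt{\gamma_N}\,\xi$.*

*(ii) Suppose there is a limit shape, and let $N\sigma(t)$ be the asymptotic standard deviation of the entries of row $\lfloor tN\rfloor$. Then $\gamma_N\to\gamma=\lim_{t\to0}\sigma^2(t)/t$. Either $\gamma>0$, or $\sigma(t)=O(t^{1-\delta})$ for every $\delta>0$.*

*(iii) If the model is monotone (Definition 2.3), then $\mu_N$ and $\gamma_N$ can be taken nonrandom.*

*(iv) Suppose $\gamma_N$ stays away from $0$. Consider the set of $k\in\mathbb Z_+$ such that row $k+1$ has more entries above $\mu_N+s\sqrt{\gamma_NN}$ than row $k$. This set converges to the determinantal process with the kernel $K_s$.*

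Thus any tangency of power type is parabolic and produces the GUE corners.

Two restrictions should be pointed out. Without monotonicity we do not prove that the center $\mu_N$ is nonrandom; this does not affect the differences $x^k_i-x^1_1$. Also, the case $\gamma=0$ does occur, for instance in the ferroelectric six-vertex model [GL]. We exclude it for weak perturbations of lozenge tilings and for arbitrary interactions with a sparse $N$th row (Proposition 5.7). For the six-vertex model we get a complete statement (Theorem 7.1).

**Theorem B.** *Consider the six-vertex model with weights $\mathsf c\ge\max(\mathsf a,\mathsf b)$ in a simply connected domain with fixed boundary conditions. Suppose the domain contains an $M\times N$ rectangle, $M=O(N)$, three sides of which carry domain wall boundary conditions. Then there are numbers $\mu_N,\gamma_N$, with $\gamma_N$ bounded away from $0$ and $\infty$, such that $(x^k_i-\mu_N)/\sqrt{\gamma_NN}$ converges to $\xi$.*

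Nothing is assumed about the rest of the domain or about the limit shape. The range of weights includes square ice, domino tilings, and the whole antiferroelectric phase.

The main tool is Proposition 4.1. It bounds the probability of a monotone event in a contact model by the probability of nearly the same event for the corners of a random matrix. The loss is small when the particles have room to spread, and it is proportional to the number of particles concerned. The proof exchanges two arrays for their minimum and maximum, a device familiar from correlation inequalities [AD] and from cluster swapping [Sh]; here it is applied to weights with no convexity. Iterating the bound carries the variance of a row from level $N$ down to a bounded level. There we use the theorem of Olshanski and Vershik [OV], as suggested in [OR].

## 1. Preliminaries and the matrix model

A *site* is a pair $\alpha=(k,i)$ of integers with $1\le i\le k$. A *pattern* is an array of real numbers $x_\alpha=x^k_i$ such that
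$$
x^{k+1}_i\ge x^k_i\ge x^{k+1}_{i+1}.\tag{1.1}
$$
Its $k$th *row* is $x^k=(x^k_1\ge\dots\ge x^k_k)$, and its $i$th *path* is the nondecreasing sequence $x^i_i,x^{i+1}_i,\dots$. For a row $b$ of length $k$ put
$$
\bar b=\frac1k\sum b_i,\qquad \operatorname{var}(b)=\frac1k\sum(b_i-\bar b)^2 .
$$

Let $\mathcal U$ be Haar distributed on $U(k)$ and let $H=\mathcal U\operatorname{diag}(b)\,\mathcal U^*$. Denote by $H_l$ the upper left $l\times l$ corner of $H$. The eigenvalues of $H_1,\dots,H_k$ form a random pattern $\xi(b)$ with top row $b$. For fixed $\mathcal U$, its entries are nondecreasing functions of $b$. We shall use four known facts.

(A) The pattern $\xi(b)$ is uniformly distributed on the polytope of patterns with top row $b$, see [Ba]. For distinct $b_i$ the volume of this polytope is $\prod_{i<j}(b_i-b_j)/(j-i)$. The case of coinciding $b_i$ follows by a limit transition. In that case the sites $(l,i)$ with $b_i=b_{i+k-l}$ are *pinned*, and the polytope has full dimension in the remaining coordinates. For $b=(a_1,\dots,a_m,w,\dots,w)$ with $a_1>\dots>a_m>w$, the volume is
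$$
\operatorname{const}(k,m)\prod_{i<j\le m}(a_i-a_j)\prod_{i\le m}(a_i-w)^{k-m}.\tag{1.2}
$$

(B) Let $k\to\infty$, and let the rows $b$ satisfy $\bar b=0$, $\max|b_i|/k\to0$ and $\operatorname{var}(b)/k\to\gamma$. Then $\xi(b)\to\sqrt\gamma\,\xi$ in the sense of finite-dimensional distributions, see [OV].

(C) If $F:U(k)\to\mathbb R$ is $1$-Lipschitz for the Hilbert–Schmidt norm, then $\operatorname{Prob}\{F>\mathbb EF+t\}\le e^{-kt^2/12}$ for $t>0$, see [MM].

(D) The moments of order at most four of the entries of $\mathcal U$ give
$$
\mathbb E\,\tfrac1l\operatorname{tr}H_l=\bar b,\qquad
\mathbb E\,\tfrac1l\operatorname{tr}H_l^2=\bar b^{\,2}+\frac{lk-1}{k^2-1}\operatorname{var}(b).
$$

**Lemma 1.1.** *Let $b=(1,\dots,1,0,\dots,0)$ have $m$ ones, and let $p\le m\le l\le k$. Then, with an absolute constant $C_1$,*
$$
\operatorname{Prob}\{\xi^l_p(b)>C_1l/k\}\le e^{-pl/12}.
$$

*Proof.* We have $\xi^l_p(b)=s_p^2$, where $s_1\ge s_2\ge\dots$ are the singular values of an $l\times m$ block of $\mathcal U$. Apply (C) to $\operatorname{Re}\langle\mathcal Ue,e'\rangle$, with $e,e'$ ranging over $\frac14$-nets of the unit spheres of $\mathbb C^m$ and $\mathbb C^l$. This gives $\mathbb Es_1\le C\sqrt{l/k}$. The function $F=(s_1^2+\dots+s_p^2)^{1/2}$ is $1$-Lipschitz, and $\sqrt p\,s_p\le F\le\sqrt p\,s_1$. It remains to use (C) with $t=\sqrt{pl/k}$. ∎

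## 2. Contact models

Fix an integer $r\ge1$. Two distinct sites are *neighbors* if each of their two coordinates differs by at most $r$.

**Definition 2.1.** A *contact model* of depth $N$ is specified by the following data.

(a) A class of *admissible* integer patterns with $N'\ge N$ rows. It is obtained by requiring some prescribed inequalities, among (1.1) and $x^k_i\ge x^k_{i+1}$, to be strict.

(b) For each site $\alpha$, a positive $r$-periodic function $g_\alpha$ on $\mathbb Z$ with mean $1$.

(c) For each set $A$ of at least two pairwise neighboring sites, a function $\Phi_A$ of $(x_\alpha)_{\alpha\in A}$. We require that $|\Phi_A|\le r$, and that $\Phi_A=0$ unless $|x_\alpha-x_\beta|\le r$ for all $\alpha,\beta\in A$.

The model is a random admissible pattern $x$ such that, given the rows $N,\dots,N'$, the law of the lower rows is proportional to
$$
W(x)=\prod_\alpha g_\alpha(x_\alpha)\cdot\exp\Big(-\sum_A\Phi_A(x)\Big).\tag{2.1}
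$$

The law of the rows $N,\dots,N'$ is arbitrary; it accounts for the rest of the domain. We write $\mathcal F_k$ for the $\sigma$-algebra generated by the rows $k,\dots,N'$. For each $k\le N$, formula (2.1) also gives the conditional law with respect to $\mathcal F_k$. The reflection $x^k_i\mapsto-x^k_{k+1-i}$ turns a contact model into another one, with $2r$ in place of $r$.

**Example 2.2.** Consider lozenge tilings of a domain with three consecutive sides at angles of $120^\circ$. On the $k$th lattice line parallel to the middle side there are $k$ lozenges crossing that line. Their positions satisfy $x^{k+1}_i>x^k_i\ge x^{k+1}_{i+1}$ and determine the tiling. The uniform measure corresponds to $W=1$.

One may give these lozenges doubly periodic weights and let them interact through any bounded potential of finite range. One may also give a weight to each elementary hexagon at which the tiling can be flipped. This is the honeycomb version of the interacting dimers of [GMT]. It is a contact model because a flip moves one entry by $\pm1$, which is possible unless a neighbor blocks the move.

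The *height function* of a pattern is $h(k,z)=\#\{i:x^k_i>z\}$.

**Definition 2.3.** A contact model is *monotone* if its height function is a part of a random integer-valued function $h$ on a finite set, with the following law. The values of $h$ on a subset (the boundary) are prescribed, and the weight of $h$ is a product of log-concave functions of differences of two of its values. These functions may vanish outside an interval.

Tilings of a fixed simply connected domain with the periodic weights of Example 2.2 are monotone. They remain so after multiplying the weight by
$$
\exp\Big(-J\sum_{k,z}\big(h(k,z)-h(k,z+d)\big)^2\Big),\qquad J\ge0 .
$$
This factor amounts to the repulsive pair potential $2J(d-|x^k_i-x^k_j|)_+$. The six-vertex model is discussed in §7.

## 3. The discrete Hermite kernel as a section of the GUE corners

Let $h_k(s)=\#\{i:\xi^k_i>s\}$ and $h_0(s)=0$. By (1.1), $h_{k+1}(s)-h_k(s)$ equals $0$ or $1$. The next statement is a form of the duality between discrete and continuous Hermite ensembles, cf. [BO2], [JN]. We include a proof.

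**Proposition 3.1.** *The random set $\{k\in\mathbb Z_+:h_{k+1}(s)>h_k(s)\}$ is determinantal with the kernel $K_s$.*

*Proof.* Let $w_0$ be the standard normal density and $w_j=He_jw_0$ for $j\ge0$. Then $w_{j-1}(x)=\int_x^\infty w_j$, and we use this relation to define $w_j$ for $j<0$. By (A), the first $n$ rows of $\xi$ have density proportional to $\det[w_{j-1}(x^n_i)]$ on the cone (1.1).

Put $z_n=1$ and consider
$$
G=\mathbb E\prod_{k=0}^{n-1}z_k^{h_{k+1}(s)-h_k(s)}=\mathbb E\prod_{k=1}^n\prod_{i=1}^kf_k(\xi^k_i),
$$
where $f_k(x)=z_{k-1}/z_k$ for $x>s$ and $f_k(x)=1$ otherwise.

Integrate out the rows $1,\dots,n-1$ in turn. Each integration replaces the functions in a determinant by their primitives and adds the constant function. Choose the primitives vanishing at $s$. We arrive at $\pm\det[\phi_j(x^n_i)]$, $0\le j<n$, where $\phi_j(x)=(x-s)^j/j!$ for $x\le s$ and $\phi_j(x)=z_{n-1-j}(x-s)^j/j!$ for $x>s$. By Andréief's identity,
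$$
G=\det\big[T_{ji}+(z_{n-1-j}-1)T^+_{ji}\big]_{j,i=0}^{n-1}\big/\det T,
$$
where
$$
T_{ji}=\int_{\mathbb R}\frac{(x-s)^j}{j!}w_i(x)dx,\qquad T^+_{ji}=\int_s^\infty\frac{(x-s)^j}{j!}w_i(x)dx=w_{i-j-1}(s).
$$

The matrix $T$ is lower triangular Toeplitz with symbol $e^{-su+u^2/2}$. Hence $T^{-1}$ has symbol $\sum_pHe_p(s)u^p/p!$. For $k=n-1-j$ and $k'=n-1-j'$ we get
$$
(T^+T^{-1})_{jj'}=\sum_{p=0}^{k'}w_{k-k'-1+p}(s)\frac{He_p(s)}{p!}
=\int_s^\infty w_k\frac{He_{k'}}{k'!}=\sqrt{\frac{k!}{k'!}}\,K_s(k,k').
$$
The middle equality is repeated integration by parts. Thus $G=\det[\delta_{kk'}+(z_k-1)K_s(k,k')]$, as required. ∎

## 4. The comparison inequality

Fix $1\le m\le k\le N$, and fix the rows $k,\dots,N'$ of a contact model. Let
$$
\Lambda=\{(l,i):l<k,\ i\le\min(l,m)\}
$$
be the set of sites of the first $m$ paths below row $k$. A set $E\subset\mathbb R^\Lambda$ is *increasing* if $y\in E$ and $y'\ge y$ imply $y'\in E$. Adding a number to an array means adding it to all entries. In this section the constants $C,C_0$ depend only on $r$.

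**Proposition 4.1.** *Let $b_1\ge\dots\ge b_k$ be real numbers such that $b_i\ge x^k_i$ for all $i$ and $b_i=b_k$ for $i>m$. Let $T\ge Ck$ and $T\ge(b_1-b_k)/\sqrt k$. Then for every increasing Borel set $E\subset\mathbb R^\Lambda$,*
$$
\operatorname{Prob}\{x\in E\mid\mathcal F_k\}\le
\exp\Big(Cmk\Big(\frac kT+k^{-1/3}\Big)\Big)\,\operatorname{Prob}\{\xi(b)+4T\in E\}^{1/2}.\tag{4.1}
$$

By reflection, a similar bound holds for decreasing events which depend on the $m$ smallest entries of the rows.

*Proof.* Put $w=b_k$ and $a_i=b_i+T(2-i/k)$ for $i\le m$. For real $d$, let $P(d)\subset\mathbb R^\Lambda$ be the polytope of arrays $y$ which, completed by $y^k_i=a_i$, satisfy
$$
y^{l+1}_i-y^l_i\ge d,\qquad y^l_i-y^{l+1}_{i+1}\ge d\ \ (i<m),\qquad y^m_m-w\ge d .
$$
Set $\rho(l,i)=l-2i+m+1$, so that $1\le\rho\le2k$. The translation $y\mapsto y-d\rho$ maps $P(d)$ onto the polytope from (A) whose top row consists of the numbers $a_i-d\rho(k,i)$ and of $k-m$ copies of $w$.

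We have $a_i-a_j\ge(j-i)T/k$ and $a_i-w\ge T$. Therefore (1.2) gives, for fixed $d>0$ and $T\ge4dk$,
$$
\operatorname{Vol}P(-d)\le e^{C(d)\,mk^2/T}\operatorname{Vol}P(d).\tag{4.2}
$$
It also follows from (A) that a uniform point of $P(-d)$ can be coupled to lie below $\xi(b)+2T+2dk$.

For an integer array $y$ put $g(y)=\prod_{\alpha\in\Lambda}g_\alpha(y_\alpha)$, and regard $g$ as a measure on $\mathbb Z^\Lambda$. For each $\alpha$, cut $\mathbb R$ into consecutive cells of lengths $g_\alpha(n)$, $n\in\mathbb Z$, with the zeroth cell starting at $0$. The $n$th cell lies in $[n-r,n+r]$. So $g(y)$ is the volume of a box lying within distance $r$ of $y$ in each coordinate. These boxes tile $\mathbb R^\Lambda$, whence
$$
\operatorname{Vol}P(d+2r)\le g(P(d))\le\operatorname{Vol}P(d-2r).\tag{4.3}
$$

Let $F=(F_\alpha)$ be a family of subsets of $\mathbb Z$ with at most $(2r+1)^3$ elements each. Call $\alpha\in\Lambda$ *crowded* if $y_\alpha\in F_\alpha$, or if $|y_\alpha-y_\beta|\le r$ for some neighbor $\beta\in\Lambda$. Let $J(y,F)$ be the number of crowded sites.

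**Lemma 4.2.** *For each $\lambda>0$ there is $d=d(\lambda,r)$ such that, for every $F$,*
$$
\sum_{y\in P(0)\cap\mathbb Z^\Lambda}g(y)e^{\lambda J(y,F)}\le\operatorname{Vol}P(-d).
$$

*Proof.* Color the sites by the residues of their two coordinates modulo $r+1$. By Hölder's inequality, it suffices to count the crowded sites of one color, say red, with $\lambda$ replaced by $(r+1)^2\lambda$.

Fix the entries of the other colors. No two red sites are neighbors, so the red entries range independently over the integer points of certain intervals $I_\alpha$. At most $2(2r+1)^3$ values make a given red site crowded. Hence summation over $y_\alpha$ produces a factor of at most $|I_\alpha|+2d'$, where $d'=d'(\lambda,r)$.

Enlarge each $I_\alpha$ by $d'$ on both sides. Take the product of these intervals and of the cells of the fixed entries. This is a box in $P(-d'-2r)$, and its volume bounds the contribution of the fixed entries to the sum. Different choices of the fixed entries give disjoint boxes. ∎

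We return to the proposition. Let $x\in E$ be admissible, let $y$ be an integer point of $P(r+1)$, and let $t\in r\mathbb Z\cap[0,T]$. Define, on $\Lambda$,
$$
x'=\min(x,y+t),\qquad y'=\max(x-t,y),\qquad S=\{\alpha\in\Lambda:x_\alpha>y_\alpha+t\},
$$
and put $x'=x$ outside $\Lambda$.

Inequalities of the form $x_\alpha-x_\beta\ge\operatorname{const}$ are preserved by taking minima and maxima. On row $k$ we have $a_i+t\ge x^k_i$. The entries $x^l_i$ with $i>m$ and $l\le k$ are at most $w$, while those of $y$ exceed $w+1$. It follows that $x'$ is admissible and $y'\in P(0)$. The triple $(x,y,t)$ can be recovered from $(x',y',t,S)$.

Next we compare the weights. By periodicity, $g(x)g(y)=g(x')g(y')$. Let $F_\alpha(x,t)$ be the set of integers within distance $r$ of one of the numbers $x_\beta-t$, where $\beta$ ranges over all neighbors of $\alpha$. A term $\Phi_A$ can change only if $A$ contains a site $\alpha\in S$.

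- If $\Phi_A(x)\ne0$, then $x_\alpha=y'_\alpha+t$ is within $r$ of a neighboring entry $x_\beta$. That entry equals $y'_\beta+t$ or $x'_\beta$. So $\alpha$ is crowded for $(y',F(x',t))$.
- If $\Phi_A(x')\ne0$, then in the same way $\alpha$ is crowded for $(y,F(x,t))$.

Consequently, with some $C_0\ge1$,
$$
W(x)g(y)\le W(x')g(y')\exp\big(C_0J(y,F(x,t))+C_0J(y',F(x',t))\big).\tag{4.4}
$$

Take $d\ge3r+1$ as in Lemma 4.2 with $\lambda=2C_0$. For a fixed $x$, choose $t$ uniformly and, independently, choose $y\in P(r+1)$ with probability proportional to $g(y)$. Jensen's inequality, Lemma 4.2, (4.3) and (4.2) give
$$
\mathbb E\,J(y,F(x,t))\le Cmk^2/T .
$$

Along each path, the set $S$ splits into runs of consecutive sites. If a run ends at $(l,i)$, then
$$
x^l_i-y^l_i>t\ge x^{l+1}_i-y^{l+1}_i\ge x^l_i-y^{l+1}_i .
$$
Given $y$, this has probability at most $2(y^{l+1}_i-y^l_i)/T$. So the expected number of runs is at most $2m(a_1-w)/T\le6m\sqrt k$.

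By Markov's inequality, with probability at least $\frac12$ we have both $J(y,F(x,t))\le Cmk^2/T$ and at most $24m\sqrt k$ runs. The number of sets $S$ with so few runs is at most $(k^3+1)^{24m\sqrt k}\le e^{Cmk^{2/3}}$.

Sum (4.4) over these pairs $(y,t)$ and over $x\in E$. Note that $y'+T\ge x$, so $y'+T\in E$. After division by the number of values of $t$ and by $\sum_{x'}W(x')$ we obtain
$$
\tfrac12\operatorname{Vol}P(d)\operatorname{Prob}\{x\in E\mid\mathcal F_k\}
\le e^{Cmk(k/T+k^{-1/3})}\max_F\sum_{y'\in P(0),\ y'+T\in E}g(y')e^{C_0J(y',F)}.
$$

Apply the Cauchy–Schwarz inequality and Lemma 4.2 to the last sum, and replace the integer points by their boxes. The sum is then at most $q^{1/2}\operatorname{Vol}P(-d)$, where $q$ is the probability that a uniform point $y$ of $P(-d)$ satisfies $y+T+r\in E$. For $T\ge2dk+r$, the coupling noted after (4.2) gives $q\le\operatorname{Prob}\{\xi(b)+4T\in E\}$. One more use of (4.2) yields (4.1). ∎

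## 5. Proof of the limit theorem

Put $V_k=\operatorname{var}(x^k)/k$. The space of infinite patterns is given the product topology. We fix a bounded metric for weak convergence of laws on it, and we complete finite patterns to infinite ones in any way.

**Theorem 5.1.** *Fix $r$ and $L$. For each $N$ take a contact model of depth $N$ such that $x^N_1-x^N_N\le LN$ with probability tending to $1$. If $l_N\to\infty$ slowly enough, then*
$$
\mu_N=\overline{x^{\,l_N}},\qquad \gamma_N=V_{l_N}/N
$$
*have the following properties.*

*(i) The distance between the conditional law of $(x-\mu_N)/\sqrt N$ given $\mathcal F_{l_N}$ and the law of $\sqrt{\gamma_N}\,\xi$ (with $\gamma_N$ regarded as a constant) tends to $0$ in probability.*

*(ii) There is $C=C(r,L)$ such that, for each fixed $t\in(0,1]$, with probability tending to $1$,*
$$
\gamma_N\le C,\qquad|\gamma_N-V_{\lfloor tN\rfloor}/N|\le Ct^{1/10}.
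$$

*(iii) Suppose that $\operatorname{var}(x^{\lfloor tN\rfloor})/N^2$ converges in probability to a number $\sigma^2(t)$ for each $t\in(0,1]$. Then $\gamma=\lim_{t\to0}\sigma^2(t)/t$ exists, and $\gamma_N\to\gamma$ in probability. If $\gamma=0$, then $\sigma(t)=O(t^{1-\delta})$ for every $\delta>0$.*

*Proof.* We show that $V_k$ is almost conserved as $k$ decreases, and that it is not carried by a few extreme entries. To measure the extreme entries, fix $\kappa\in(0,\frac1{10}]$ and put
$$
R_k=\max_{1\le p\le(k+1)/2}(p/k)^\kappa(x^k_p-x^k_{k+1-p}),\qquad U_k=(R_k+k)^2/k .
$$
If $x_*$ is the median of row $k$, then for all $p$
$$
x^k_p-x_*\le R_k(k/p)^\kappa,\qquad x_*-x^k_{k+1-p}\le R_k(k/p)^\kappa.\tag{5.1}
$$
In particular, $V_k\le CU_k$. In Lemmas 5.2–5.4 we assume $k\le N$, all probabilities are conditional on $\mathcal F_k$, and the constants depend only on $r$ and $\kappa$.

**Lemma 5.2.** *There is an integer $Q\ge2$ such that for $k=Ql$, with probability at least $1-Ce^{-cl}$,*
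$$
U_l\le\tfrac12Q^{4\kappa-1}U_k+C_2(V_k+k).\tag{5.2}
$$

*Proof.* Choose $Q$ with $Q^\kappa\ge4(2C_1+5)$, and an integer $D\ge Q^{1/\kappa}$. Put $R=R_k+C'k$, where $C'$ is a large constant. We may assume that $k$ is large. Let us bound $x^l_p$ from above.

If $Dp>l$, then $x^l_p\le x^k_p\le x_*+C\operatorname{var}(x^k)^{1/2}$ by Chebyshev's inequality.

If $m=Dp\le l$, put $p'=\lceil p/2\rceil$ and
$$
b_i=x_*+R\cdot\begin{cases}k^\kappa,&i<p',\\(k/p')^\kappa,&p'\le i\le m,\\(k/m)^\kappa,&i>m.\end{cases}
$$
By (5.1), $b\ge x^k$. The matrix $H$ with spectrum $b$ is the sum of the scalar $b_k$, a multiple of a projection of rank $m$, and a matrix of rank at most $p'-1$. Since $p-(p'-1)\ge p'$, Weyl's inequality and Lemma 1.1 give
$$
\xi^l_p(b)\le x_*+R(k/m)^\kappa+C_1Q^{-1}R(k/p')^\kappa
$$
outside an event of probability at most $e^{-pl/24}$.

Apply Proposition 4.1 with $T=R/Q$. The first factor in (4.1) is $\exp(CDQ\,pl\,(Qk/R+k^{-1/3}))$. For large $C'$ and $k$ it is at most $e^{pl/96}$. So, outside an event of probability at most $e^{-pl/96}$,
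$$
x^l_p-x_*\le R\big((k/m)^\kappa+C_1Q^{-1}(k/p')^\kappa+4/Q\big)\le(2C_1+5)Q^{\kappa-1}R\,(l/p)^\kappa .
$$

Sum the exceptional probabilities over $p$, and treat the lower entries by reflection. We get
$$
R_l\le\tfrac12Q^{2\kappa-1}R_k+C\big(\operatorname{var}(x^k)^{1/2}+k\big),
$$
which implies (5.2). ∎

**Lemma 5.3.** *For $k/Q\le l\le k$, with probability at least $1-Ce^{-cl}$,*
$$
|V_l-V_k|\le CU_k\big((k/U_k)^{1/10}+k^{-1/10}\big).\tag{5.3}
$$

*Proof.* Measure positions from $x_*$. Put
$$
R=R_k+k,\qquad\tau=(k/R)^{1/4}+k^{-1/8},\qquad M=R\tau^{-\kappa}.
$$
Since $\tau M^2\le CR^2\tau^{4/5}$, it suffices to prove
$$
\big|\operatorname{var}(x^l)-\tfrac lk\operatorname{var}(x^k)\big|\le C\tau M^2.\tag{5.4}
$$

By interlacing, $\sum_i\varphi(|x^l_i|)\le\sum_i\varphi(|x^k_i|)$ for each nondecreasing $\varphi$ with $\varphi(0)=0$. In particular, both variances are $O(R^2)$, so we may assume that $\tau$ is less than a small constant.

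By (5.1), at most $2\tau k$ entries of $x^k$ lie outside $[-M,M]$, and the sum of their squares is at most $Ck\tau M^2$. The same then holds for $x^l$. Let $\chi$ be the projection of $\mathbb R$ onto $[-M,M]$. Applying $\chi$ to the entries changes both variances by $O(\tau M^2)$.

Let $f$ be one of the functions $M\chi$, $(\chi_+)^2$, $-(\chi_-)^2$. It is nondecreasing, bounded by $M^2$ in absolute value, and $2M$-Lipschitz. Take $H$ with spectrum $b=x^k$ and put $\widetilde H=\chi(H)$.

The rank of $H-\widetilde H$ is at most $2\tau k$. Hence $\frac1l\operatorname{tr}f(H_l)$ and $\frac1l\operatorname{tr}f(\widetilde H_l)$ differ by $O(\tau M^2)$. By the Hoffman–Wielandt inequality, the latter quantity is a $4M^2l^{-1/2}$-Lipschitz function of $\mathcal U$. By (C), it is within $\tau M^2$ of its mean outside an event of probability at most $2e^{-c\tau^2k^2}$.

Apply Proposition 4.1 and its reflected version with $m=k$ and $T=\tau R$. Their hypotheses hold because $k/T\le\tau^3$ and $b_1-b_k\le Rk^\kappa$. The first factor in (4.1) is at most $e^{C\tau^{8/3}k^2}$, and a shift by $4T$ changes $f$ by at most $8\tau M^2$. Therefore
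$$
\Big|\tfrac1l\sum_if(x^l_i)-\mathbb E\,\tfrac1l\operatorname{tr}f(\widetilde H_l)\Big|\le C\tau M^2
$$
outside an event of probability at most $Ce^{-c\tau^2k^2}\le Ce^{-ck}$. The three choices of $f$, together with (D), give (5.4). ∎

**Lemma 5.4.** *For any $l\le k$, with probability at least $1-Ce^{-cl}$,*
$$
U_l\le CU_k,\qquad|V_l-V_k|\le CU_k\big((k/U_k)^{1/10}+l^{-1/10}\big).
$$

*Proof.* Choose $n$ so that $k_0=lQ^n\in(k/Q,k]$, and put $k_j=k_0Q^{-j}$. Interlacing gives $U_{k_0}\le CU_k$. Apply Lemma 5.3 to the step $k\to k_0$, and both lemmas to the steps $k_j\to k_{j+1}$. The exceptional probabilities add up to at most $Ce^{-cl}$. Set
$$
B_j=\max\big(U_{k_j}/(4C_2),\ V_{k_j}+k_j,\ U_k\big),\qquad
\varepsilon_j=(k_j/U_k)^{1/10}+k_j^{-1/10}.
$$
By (5.2), $U_{k_{j+1}}/(4C_2)\le B_j$. By (5.3), $|V_{k_{j+1}}-V_{k_j}|\le C\varepsilon_jB_j$. Hence $B_{j+1}\le(1+C\varepsilon_j)B_j$. On the other hand, $U_k\ge k$, so
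$$
\sum_j\varepsilon_j\le C\big((k/U_k)^{1/10}+l^{-1/10}\big)\le C .
$$
Thus $B_j\le CB_0\le CU_k$ for all $j$,and the bound for $V_l-V_k$ follows by summation. ∎

**Lemma 5.5.** *Let $l$ be fixed and $N\to\infty$. Fix the rows $l,\dots,N'$ in such a way that $(x^l-z_N)/\sqrt N\to b$ for some numbers $z_N$. Then the first $l$ rows of $(x-z_N)/\sqrt N$ converge in distribution to $\xi(b)$.*

*Proof.* Condition also on the entries at the sites pinned by $b$. After rescaling, the other entries range over a lattice of mesh $N^{-1/2}$. The admissible lattice points lie within $o(1)$ of the polytope from (A). For large $N$ they include all lattice points of any given compact subset of its interior.

The terms $\Phi_A$ containing these entries are bounded and finite in number, and they vanish except on a fraction $o(1)$ of the points. The factors $g_\alpha$ average to $1$. So the limit law is uniform on the polytope, and (A) applies. ∎

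Now we finish the proof of the theorem. Take $\kappa=\frac1{10}$. By assumption, $U_N\le(L+1)^2N$ with probability tending to $1$.

Fix a large $l$. By Lemma 5.4, we have $U_l\le CN$ outside an event of probability at most $Ce^{-cl}+o(1)$. In that case
$$
V_l\le CN,\qquad x^l_1-x^l_l\le R_l\,l^{\kappa}\le C\sqrt N\,l^{3/5}.\tag{5.5}
$$
So the row $b=(x^l-\overline{x^l})/\sqrt N$ lies in a compact set. By Lemma 5.5, the conditional law of the rescaled first $l$ rows approaches that of $\xi(b)$, uniformly on this event.

By (5.5), $\max|b_i|/l\le Cl^{-2/5}$ and $\operatorname{var}(b)/l=V_l/N\le C$. By (B), the distance between the laws of $\xi(b)$ and $\sqrt{V_l/N}\,\xi$ tends to $0$ as $l\to\infty$, uniformly in such $b$. This proves (i) for any sufficiently slow $l_N$.

Claim (ii) follows from Lemma 5.4 applied to the pairs $\lfloor tN\rfloor\le N$ and $l_N\le\lfloor tN\rfloor$. The first assertion of (iii) follows from (ii).

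Finally, suppose that $\gamma=0$, and let $\kappa$ be arbitrary. Fix $t$ and take the levels $k_j$ from the proof of Lemma 5.4 with $k=N$ and $l=\lfloor tN\rfloor$. Their number is bounded. Lemma 5.4 for the pair $l_N\le k_j$ gives
$$
V_{k_j}\le CU_{k_j}^{9/10}k_j^{1/10}+o(N)
$$
in probability. By Young's inequality and (5.2),
$$
U_{k_{j+1}}\le\tfrac34Q^{4\kappa-1}U_{k_j}+Ck_j+o(N).
$$
Iterating, we get $U_l\le CNt^{1-4\kappa}+o(N)$ with $C$ independent of $t$. Hence $\sigma^2(t)\le Ct^{2-4\kappa}$, and $\kappa$ can be arbitrarily small. ∎

**Corollary 5.6.** *In Theorem 5.1, assume that $\gamma_N\ge c>0$ with probability tending to $1$. Fix $s\in\mathbb R$ and put $z=\mu_N+s\sqrt{\gamma_NN}$. Then the random set $\{k\in\mathbb Z_+:h(k+1,z)>h(k,z)\}$ converges to the determinantal process with the discrete Hermite kernel $K_s$.*

*Proof.* Combine Theorem 5.1(i) with Proposition 3.1, noting that the variables $\xi^k_i$ have no atoms. ∎

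Because the constants above are uniform in the interaction, positivity of $\gamma_N$ is a stable property. This leads to the following two criteria.

**Proposition 5.7.** *In each of the following cases of Theorem 5.1, $\gamma_N\ge c>0$ with probability tending to $1$.*

*(a) The interaction is arbitrary, $x^N_1-x^N_N\le L_0\operatorname{var}(x^N)^{1/2}$, and $\operatorname{var}(x^N)\ge A_0N^2$, where $A_0=A_0(r,L_0)$ is large enough.*

*(b) The admissible patterns are those of Example 2.2. The row $x^N$ is nonrandom, and the empirical distribution of $x^N/N$ converges to a measure of variance greater than $\frac1{12}$. All $|\Phi_A|$ and $|\log g_\alpha|$ are at most $\delta$, where $\delta>0$ depends on $r$, $L$ and that measure.*

Case (a) covers an equally spaced row with large spacing, as well as a sufficiently elongated hexagon. The variance condition in (b) excludes only the densely packed row.

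*Proof.* (a) Here $V_N\ge A_0N$ and $U_N\le(L_0+1)^2V_N$. For large $A_0$, Lemma 5.4 gives $V_{l_N}\ge V_N/2$.

(b) For uniform tilings there is a limit shape, and a macroscopic deviation from it has probability at most $e^{-cN^2}$, see [CKP], [Go2]. The corresponding value $\gamma^0$ of $\gamma$ is positive, see [GP], [No].

Choose $t$ with $Ct^{1/10}<\gamma^0/4$, where $C$ is taken from Theorem 5.1(ii). Under the uniform measure, the event $V_{\lfloor tN\rfloor}<\gamma^0N/2$ has probability at most $e^{-cN^2}$. The density of the interacting measure with respect to the uniform one is at most $e^{C'\delta N^2}$. So for small $\delta$ this event remains negligible, and Theorem 5.1(ii) gives $\gamma_N\ge\gamma^0/4$. ∎

## 6. Monotone models

In [AG] the center is controlled through a bound on the height fluctuations in the whole domain. Here we use instead the fact that the entry $x^1_1$ has almost no influence on a distant row.

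**Theorem 6.1.** *If the models in Theorem 5.1 are monotone, then there are numbers $\mu_N^0$ and $\gamma_N^0$ such that $(\mu_N-\mu^0_N)/\sqrt N\to0$ and $\gamma_N-\gamma_N^0\to0$ in probability.*

*Proof.* Conditioning on $x^1_1=y$ amounts to prescribing the boundary values $h(1,z)=\mathbf 1_{z<y}$. For $y\le y'$, the two conditional laws can be coupled so that
$$
h\le h'\le h+1\quad\text{everywhere}.\tag{6.1}
$$

This is the standard monotone coupling, cf. [CEP], [Sh]. Let us recall the argument. By log-concavity, replacing two height functions by their minimum and maximum does not decrease the product of their weights. By [AD], the law of $h$ is therefore stochastically increasing in the prescribed values. Moreover, adding $1$ to these values adds $1$ to $h$. Now reveal $h$ and $h'$ point by point, using the quantile coupling at each step. Both inequalities in (6.1) are preserved.

Take two independent samples of $x^1_1$ and extend them by this coupling to patterns $x$ and $x'$. Each pattern has the original law, and $x'$ is independent of $x^1_1$.

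Let $l=l_N\ge2$. Since $|h-h'|\le1$, the convex hulls of the rows $x^l$ and $x'^l$ intersect. By (5.5), with probability tending to $1$, both rows lie in an interval $I$ of length $C\sqrt N\,l^{3/5}$. For any smooth $f$,
$$
\Big|\sum_if(x^l_i)-\sum_if(x'^l_i)\Big|=\Big|\int_If'(z)\big(h(l,z)-h'(l,z)\big)dz\Big|\le\int_I|f'(z)|dz .
$$
Taking $f$ linear and quadratic, we get
$$
|\mu_N-\mu_N'|/\sqrt N\le Cl^{-2/5},\qquad|\gamma_N-\gamma'_N|\le Cl^{-4/5}.\tag{6.2}
$$

By (6.2) and Theorem 5.1, the variables $(x^1_1-x'^1_1)/\sqrt N$ are tight. Hence, if $z_N$ is a median of $x^1_1$, the triples
$$
\big((x^1_1-z_N)/\sqrt N,\ (\mu_N-z_N)/\sqrt N,\ \gamma_N\big)
$$
are tight. Let $(Y,\mu,\gamma)$ be a subsequential limit. By (6.2), $Y$ is independent of $(\mu,\gamma)$. By Theorem 5.1(i), the conditional law of $Y$ given $(\mu,\gamma)$ is normal with mean $\mu$ and variance $\gamma$. This forces $(\mu,\gamma)$ to be constant. So the medians of $\mu_N$ and $\gamma_N$ can serve as $\mu_N^0$ and $\gamma^0_N$. ∎

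This completes the proof of Theorem A.

## 7. The six-vertex model

A six-vertex configuration is a set of *occupied* edges of the square lattice which form up-right paths. The paths may touch at vertices but may not share edges. A vertex has weight $\mathsf a$ if none or all of its edges are occupied, weight $\mathsf b$ if a single path goes straight through it, and weight $\mathsf c$ if a single path turns at it. The weights are positive.

Consider a finite simply connected domain with prescribed states of the boundary edges. Assume that it contains the rectangle $\{1,\dots,M\}\times\{1,\dots,N\}$. Assume also that the edges leaving this rectangle on the left, at the bottom and on the right are boundary edges, the left ones being occupied and the others empty. Then exactly $k$ vertical edges are occupied just above the $k$th row of vertices. Their abscissas $x^k_1>\dots>x^k_k$ form a pattern with strictly decreasing rows, and this pattern determines the configuration in the rectangle.

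**Theorem 7.1.** *Fix $L$ and weights with $\mathsf c\ge\max(\mathsf a,\mathsf b)$. For any sequence of such domains with $N\to\infty$ and $M\le LN$, there are numbers $\mu_N$ and $\gamma_N$, with $0<\liminf\gamma_N\le\limsup\gamma_N<\infty$, such that*
$$
\frac{x^k_i-\mu_N}{\sqrt{\gamma_NN}}\ \longrightarrow\ \xi^k_i
$$
*in the sense of finite-dimensional distributions. The horizontal edges just to the right of the abscissa $\lfloor\mu_N+s\sqrt{\gamma_NN}\rfloor$, numbered from $0$, carry a point process of occupied edges. It converges to the determinantal process with the kernel $K_s$.*

*Proof.* Let $e_k$ be the number of $i$ with $x^{k-1}_i=x^k_i$. Let $n_k$ be the number of $i$ with $x^k_i>x^{k-1}_i>x^k_{i+1}$; we call such entries $x^{k-1}_i$ *free*. The $k$th row of vertices contains $2n_k+1$ vertices of weight $\mathsf c$, and the number of its vertices of weight $\mathsf b$ is
$$
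\beta_k=\sum_ix^k_i-\sum_ix^{k-1}_i-k+2e_k .
$$
Put $e=\sum_{k\le N}e_k$ and $n=\sum_{k\le N}n_k$. Given $x^N$, the law of the pattern is proportional to
$$
(\mathsf b/\mathsf a)^{2e}(\mathsf c/\mathsf a)^{2n}.\tag{7.1}
$$
Both $e$ and $\binom N2-n$ count coincidences of neighboring entries. So we have a contact model, for arbitrary $\mathsf a,\mathsf b,\mathsf c$.

The height function extends to the whole domain. The weight of the vertex $(z,k)$ equals
$$
\mathsf c\,(\mathsf a/\mathsf c)^{|h(k,z-1)-h(k-1,z)-1|}\,(\mathsf b/\mathsf c)^{|h(k,z)-h(k-1,z-1)|},
$$
and the increments of $h$ across the edges are restricted to $\{0,1\}$. Hence the model is monotone for $\mathsf c\ge\max(\mathsf a,\mathsf b)$. By Theorems 5.1 and 6.1 we may take $\mu_N$ and $\gamma_N$ nonrandom. In view of Corollary 5.6, it remains to prove that $\liminf\gamma_N>0$.

**Lemma 7.2.** *There is $\varepsilon>0$ such that $\operatorname{Prob}\{n\ge\varepsilon N^2\mid x^N\}\to1$, uniformly in $x^N$.*

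*Proof.* Reflecting the pattern if necessary, we may assume that $\eta=\mathsf b^2/\mathsf a^2\le1$. Let $Z$ be the sum of the weights (7.1). Tokuyama's formula [To], with all variables equal to $1$, states that
$$
\sum\eta^e(1+\eta)^n=(1+\eta)^{\binom N2}\,\mathcal D,\qquad
\mathcal D=\prod_{i<j}\frac{x^N_i-x^N_j}{j-i}\ge1,
$$
where the sum is over the patterns with strictly decreasing rows and top row $x^N$. Since $\mathsf c\ge\mathsf a$, it follows that
$$
Z\ge\sum\eta^e\ge(1+\eta)^{\binom N2-\max n}\,\mathcal D .
$$

Let $G$ be the number of integers between $x^N_{\lfloor3N/4\rfloor}$ and $x^N_{\lceil N/4\rceil}$ which are not entries of $x^N$. If $G\ge N/10$, then at least $N^2/16$ factors of $\mathcal D$ exceed $1.1$.

If $G<N/10$, consider a row with $k\ge0.9N$. By interlacing, it has at least $0.4N-O(1)$ entries in the same interval, with at most $G+N-k\le0.2N$ vacant integers among them. So it contains at least $0.2N-O(1)$ pairs of adjacent integers. The entry of row $k-1$ lying between such a pair is not free. Thus $\binom N2-\max n\ge N^2/100$ for large $N$.

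In both cases, $Z\ge e^{cN^2}$ with $c>0$.

A configuration in the rectangle is determined by the positions of its $2n+N$ vertices of weight $\mathsf c$. Therefore the patterns with $n<\varepsilon N^2$ have total weight at most $\exp(C\varepsilon\log(1/\varepsilon)N^2)$ for large $N$. For small $\varepsilon$ this is $o(Z)$. ∎

We now use the commutation of the row operators, as is done for the domain wall square in [GP], [GL]. In the $k$th row of the rectangle, replace the weights by $(\mathsf a,t\mathsf b,\mathsf c\sqrt{\psi(t)})$, where $t$ is close to $1$ and
$$
\psi(t)=\frac{\mathsf a^2+(\mathsf c^2-\mathsf a^2-\mathsf b^2)t+\mathsf b^2t^2}{\mathsf c^2}.
$$
This preserves $\Delta=(\mathsf a^2+\mathsf b^2-\mathsf c^2)/(2\mathsf a\mathsf b)$. Row operators with an occupied left edge, an empty right edge and the same $\Delta$ commute, see [KBI]. So for each $x^N$ the new partition function of the rectangle does not depend on $k$. Comparing row $k$ with row $1$, we obtain
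$$
\mathbb E\,t^{x^1_1-1}=\mathbb E\big[t^{\beta_k}\psi(t)^{n_k}\big],\qquad 1\le k\le N.\tag{7.2}
$$
Both sides are polynomials, so (7.2) holds for all complex $t$.

Put $p=\mathsf a^2/\mathsf c^2$ and $q=\mathsf b^2/\mathsf c^2$. Then
$$
|\psi(e^{i\theta})|^2=1-\big(p+q-(p-q)^2\big)\theta^2+O(\theta^4),
$$
and $p+q>(p-q)^2$ because $0<p,q\le1$.

By Lemma 7.2, for large $N$ there is $k$ with $\mathbb En_k\ge\varepsilon N/2$. Since $n_k\le N$, we have $n_k\ge\varepsilon N/4$ with probability at least $\varepsilon/4$. Take this $k$ and $t=e^{i/\sqrt N}$ in (7.2). We get
$$
\big|\mathbb E\,e^{ix^1_1/\sqrt N}\big|\le1-c',\qquad c'>0 .
$$
By Theorems 5.1 and 6.1, the left-hand side equals $e^{-\gamma_N/2}+o(1)$. Hence $\liminf\gamma_N>0$. ∎

Solvability of the six-vertex model was used only to rule out $\gamma_N\to0$. The weights $\mathsf a=\mathsf b=\mathsf c$ give square ice, and the weights with $\mathsf c^2=\mathsf a^2+\mathsf b^2$ correspond to domino tilings [EKLP]. For $\mathsf c<\max(\mathsf a,\mathsf b)$, Theorem 5.1 still applies. In that range we have not shown that the center is nonrandom, nor that $\Delta<1$ implies $\gamma>0$.
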